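\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\ld}{\lambda^{\downarrow}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}

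\title[Real-rooted polynomials]{Second order regularity and symmetric representations of real-rooted polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the roots of any curve of monic real-rooted polynomials of degree $d$ with $W^{2d,1}$-coefficients can be chosen locally in $W^{2,1}$, with uniform bounds. In several parameters, $C^{2d-1,1}$-coefficients give locally difference-convex roots. Hypothesis and conclusion are both sharp. This extends Rainer's theorem on the roots of a fixed G\r{a}rding hyperbolic polynomial. We also show that every curve of real-rooted polynomials of class $C^{sd-1,1}$ is the characteristic polynomial of a $C^{s-1,1}$-curve of real symmetric matrices.
\end{abstract}

\maketitle

\section{Introduction}

Consider a monic polynomial
\[
P_a(Z)=Z^d+\sum_{j=1}^d a_jZ^{d-j}
\]
whose coefficients are functions on an open set $U\subseteq\R^m$ and whose roots are real at every point. A \emph{system of the roots} is a map $\la:U\to\R^d$ with $P_a=\prod_j(Z-\la_j)$. By Bronshtein's theorem \cite{Br,PR15}, continuous systems are locally Lipschitz if $a\in C^{d-1,1}(U)$. (H\"older conditions on open sets are understood locally.) For $m=1$ there is a $C^1$-system if $a\in C^d$, and a twice differentiable one if $a\in C^{2d}$ \cite{COP}. Even for $a\in C^\infty$ there need not be a $C^{1,\al}$-system for any $\al>0$ \cite{BBCP}. These results leave open whether the second derivatives are integrable.

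Rainer \cite[Theorem 4.6]{Ra} proved that they are in a special case. If $f$ is a \emph{fixed} homogeneous polynomial which is G\r{a}rding hyperbolic with respect to $v$, and $x$ is a $W^{2,1}_{\loc}$-curve, then the roots of $T\mapsto f(x(t)-Tv)$ can be chosen in $W^{2,1}_{\loc}$. This covers the eigenvalues of Hermitian matrices. The proof rests on G\r{a}rding's convexity theorem \cite{Ga}; when $f$ itself varies smoothly, only Lipschitz continuity is obtained in \cite{Ra}. To our knowledge this has remained the best result on integrability of the second derivatives; see the survey \cite{PRs}. The later papers \cite{PRc,PRe} concern stability in first order Sobolev spaces.

We show that no special structure is needed. Suppose that the roots have multiplicity at most $p$; one may always take $p=d$. By Theorem \ref{thm:roots}, the sum of the $k$ largest roots is locally semiconvex if $a\in C^{2p-1,1}(U)$, for any $m$. For $m=1$ it suffices that $a\in W^{2p,1}_{\loc}$ to get a system of class $W^{2,1}_{\loc}$, and
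\[
\|\la\|_{W^{2,1}(I_0)}\le C(d,I_0,I_1)\,\max_j\|a_j\|_{W^{2d,1}(I_1)}^{1/j}\qquad\text{for } I_0\Subset I_1.
\]
Coefficients that are of class $C^{2p-1,\al}$ for all $\al<1$ are not enough (Example \ref{ex}). In Theorem \ref{thm:Garding} we deduce Rainer's theorem for variable $f$ and $v$, with an explicit linear estimate in place of his bound for almost every member of a family.

Behind these results is a stronger fact. Theorem \ref{thm:Lax} says that, for $m=1$ and every integer $s\ge1$,
\[
a\in C^{sp-1,1}\quad\Longrightarrow\quad P_{a(t)}(Z)=\det(Z\I-A(t))\ \text{ with $A\in C^{s-1,1}$ real symmetric.}
\]
The exponent is again sharp. This is a differentiable counterpart of the Lax conjecture \cite{HV,LPR} and of Hanselka's theorem for polynomial coefficients \cite{Ha}, which is our main algebraic tool. It follows from a characterization of the spectra of $C^{s-1,1}$-curves of symmetric matrices, Theorem \ref{thm:Taylor}.

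For $d=2$ these are statements about a function $g\ge0$, and they have well-known precedents. Semiconvexity of $\sqrt g$ for $g\in C^{3,1}$ follows from the sum of squares decomposition of Fefferman and Phong \cite{FP}. Bony \cite{Bo} showed that a nonnegative $C^{2s}$-function of one variable is a sum of two squares of $C^s$-functions.

\section{Real-rooted polynomials and symmetric matrices}

We write $\ld(P)$ and $\ld(A)$ for the decreasingly ordered roots of $P$ and eigenvalues of a Hermitian matrix $A$, and $\Sym(d)$ for the real symmetric $d\times d$ matrices. We use the maximum norm on $\R^d$ and the operator norm on matrices, so that $|\ld(A)-\ld(B)|\le\|A-B\|$ by Weyl's inequality. Let $I(x,r):=[x-r,x+r]$. Throughout, $s\ge1$ is an integer. Unless stated otherwise, the constants $c,C>0$, and those implied by $\asymp$ and by the word ``bounded'', depend only on $d$ and $s$.

Two reductions will be used repeatedly. \emph{Cutting off}: replacing $a_j$ by $\chi^ja_j$, for a function $\chi\ge0$, multiplies the ordered roots by $\chi$. \emph{Splitting}: near any point $x_0$, the polynomial $P_a$ is a product of monic factors, one for each distinct root of $P_{a(x_0)}$, whose coefficients are real analytic functions of $a$; cf.\ \cite[Lemma 3.2]{PR15}.

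The operator in the next lemma was introduced by Nuij \cite{Nu}. The separation estimate in the proof is due to Wakabayashi \cite{Wa}.

\begin{lemma}\label{lem:Nuij}
There is $c_0=c_0(d)>0$ with the following property. Let $P_a$ be real-rooted, $|a|\le1$, $\ep\in\R$, and let $b\in\R^d$ satisfy $|b-a|\le c_0\min\{|\ep|,|\ep|^d\}$. Then $R:=(1+\ep\p_Z)^{d-1}P_b$ is real-rooted and $|\ld(R)-\ld(P_a)|\le C|\ep|$.
\end{lemma}

\begin{proof}
We may assume $\ep>0$. If $P$ has the roots $\la_1\ge\dots\ge\la_d$ and $\la_{d+1}:=-\infty$, then $P+\ep P'$ has real roots $\mu_j\in[\la_{j+1},\la_j]$ with $\sum_j(\la_j-\mu_j)=d\ep$. If $\la_j-\la_{j+1}\ge c\ep$, then $\sum_i(\la_i-\mu_j)^{-1}=\ep^{-1}$. Hence $(\la_j-\mu_j)^{-1}\le\ep^{-1}+d(\mu_j-\la_{j+1})^{-1}$, and so $\mu_{j-1}-\mu_j\ge\la_j-\mu_j\ge c'\ep$ when $j\ge2$.

After $d-1$ steps we find that the roots $\nu_j$ of $R_0:=(1+\ep\p_Z)^{d-1}P_a$ are $3c\ep$-separated and within $C\ep$ of those of $P_a$. At the two points $\nu_j\pm c\ep$ the values of $R_0$ have opposite signs and modulus at least $(c\ep)^d$, while $|R-R_0|\le C|b-a|(1+\ep)^{d-1}\le Cc_0\ep^d$. For small $c_0$, there is thus a root of $R$ between them.
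\end{proof}

\begin{theorem}[{Hanselka \cite[Theorem 1 and Section 5]{Ha}}]\label{thm:Hanselka}
Let $R\in\R[t,Z]$ be monic of degree $d$ in $Z$ and real-rooted for all $t\in\R$. Then $R=\det(Z\I-B(t))$ for a symmetric matrix $B$ over $\R[t]$. If $R$ is irreducible, $B$ can be chosen such that $Z\mapsto B$ extends to an $\R[t]$-algebra homomorphism on the integral closure of $\R[t,Z]/(R)$ whose values are symmetric matrices over $\R[t]$.
\end{theorem}

The second assertion is recorded in the remark in the introduction of \cite{Ha}; see also \cite[Theorem 11.2]{HK}. It is not needed before Section \ref{sec:finite}.

\begin{proposition}\label{prop:one}
Let $P_{a(t)}$ be real-rooted with $|a(t)|\le1$ for all $t\in\R$. Let $x\in\R$ and $\omega>0$, and suppose that $|a(t)-b(t)|\le\omega|t-x|^{sd}$ on $\R$ for a polynomial map $b$. Then there is a polynomial $A_x:\R\to\Sym(d)$ of degree $<s$ such that
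\[
|\ld(A_x(t))-\ld(P_{a(t)})|\le C\omega^{1/d}|t-x|^s,\qquad t\in\R.
\]
\end{proposition}

\begin{proof}
After an affine change of $t$ we have $x=0$ and $\omega=c_0$. Put $\ep(t):=t^s(1+t^2)^{sd}$, so that $|t|^{sd}\le\min\{|\ep(t)|,|\ep(t)|^d\}$. By Lemma \ref{lem:Nuij} and Theorem \ref{thm:Hanselka}, $(1+\ep(t)\p_Z)^{d-1}P_{b(t)}$ is the characteristic polynomial of a symmetric polynomial matrix $B(t)$, and $|\ld(B(t))-\ld(P_{a(t)})|\le C|\ep(t)|$. Thus $\|B(t)\|\le2+C|\ep(t)|$ on $\R$, which bounds the degree and the coefficients of $B$. Let $A_0$ be the part of $B$ of degree $<s$. For $|t|\le1$ the assertion follows from Weyl's inequality. For $|t|\ge1$ it follows from $\|A_0(t)\|\le C|t|^{s-1}$ and $|\ld(P_{a(t)})|\le2$.
\end{proof}

\section{Difference-convex functions}

A function is \emph{locally semiconvex} if it is locally the sum of a convex function and a quadratic polynomial. It is \emph{locally DC} if it is locally a difference of two convex functions. Such functions are locally Lipschitz, and a continuous selection from finitely many locally DC functions is locally DC \cite[Lemma 4.8]{VZ}. A continuous function $\nu$ of one variable is locally DC if and only if $\nu''$ is a Radon measure. It then has one-sided derivatives $\nu'(t\pm)$, and these are the one-sided limits of $\nu'$.

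The next lemma isolates the last step of Rainer's argument and makes it quantitative.

\begin{lemma}\label{lem:DC}
Let $P_a$ be real-rooted on an open interval $I$, with $a\in W^{2,1}_{\loc}$. Suppose that $\nu:=\ld(P_a)$ is locally DC.
\begin{enumerate}
\item Every differentiable system $\la$ of the roots is of class $C^1\cap W^{2,1}_{\loc}$. For open intervals $J\subseteq I$ we have $\|\la'\|_{L^\infty(J)}\le\|\nu'\|_{L^\infty(J)}$ and $\|\la_j''\|_{L^1(J)}\le\sum_i|\nu_i''|(J)$.
\item A differentiable system exists provided that, for all $t\in I$,
\begin{equation}\label{eq:match}
\big(\nu_i(t),\nu_i'(t-)\big)_i=\big(\nu_i(t),\nu_i'(t+)\big)_i\quad\text{as unordered $d$-tuples.}
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For each $t$ there are $i$ and $t_n\downarrow t$ with $\la_j(t_n)=\nu_i(t_n)$, so that $\la_j'(t)=\nu_i'(t+)$. This gives the first bound. By Darboux's theorem, the interval between $\la_j'(t_1)$ and $\la_j'(t_2)$ is covered by the ranges of the functions $\nu_i'(\cdot+)$ on $[t_1,t_2]$. Hence
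\[
|\la_j'(t_2)-\la_j'(t_1)|\le\sum_i|\nu_i''|((t_1,t_2]).
\]
So $\la_j'$ has locally bounded variation. Having no jumps, it is continuous. By \cite[Lemma 4.4]{Ra}, the derivatives of a $C^1$-system of the roots of a polynomial with $W^{2,1}_{\loc}$-coefficients map null sets to null sets. By the Banach--Zarecki theorem $\la_j'$ is locally absolutely continuous, and the second bound follows.

(2) The unordered tuple \eqref{eq:match} of points of $\R^2$ is continuous in $t$. So it has a continuous parameterization $(\la_j,\mu_j)_j$, by \cite[Theorem II.5.2]{Ka}. Let $t_n\to t$ from one side. Along a subsequence, $(\la_j(t_n),\mu_j(t_n))=(\nu_i(t_n),\nu_i'(t_n+))$ with a fixed $i$. In the limit, $\la_j(t)=\nu_i(t)$ and $\mu_j(t)$ is the derivative of $\nu_i$ at $t$ from that side. Thus the difference quotients of $\la_j$ tend to $\mu_j(t)$.
\end{proof}

\section{Roots of real-rooted polynomials}

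Let $\si_k$ denote the sum of the $k$ largest roots.

\begin{theorem}\label{thm:roots}
Let $P_a$ be real-rooted of degree $d$ on an open set $U\subseteq\R^m$, and suppose that all roots have multiplicity at most $p$.
\begin{enumerate}
\item If $a\in C^{2p-1,1}(U)$, then $\si_1,\dots,\si_d$ are locally semiconvex, and every continuous root is locally DC.
\item If $U$ is an interval and $a\in W^{2p,1}_{\loc}(U)$, then there is a differentiable system $\la$ of the roots, and every such system is of class $C^1\cap W^{2,1}_{\loc}$.
\item If in \textup{(2)} $I_0\Subset I_1\subseteq U$ are bounded open intervals and $a\in W^{2d,1}(I_1)$, then
\[
\|\la\|_{W^{2,1}(I_0)}\le C(d,I_0,I_1)\,\max_j\|a_j\|_{W^{2d,1}(I_1)}^{1/j}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
First let $a\in W^{2d,1}(\R)$ have compact support and satisfy $|a|\le1$. Let $\omega-1$ be the uncentered Hardy--Littlewood maximal function of $|a^{(2d)}|$. The Taylor polynomial of $a$ at $x$ of degree $2d-1$ differs from $a(t)$ by at most $\omega(x)|t-x|^{2d}$. If $\omega(x)<\infty$, Proposition \ref{prop:one} with $s=2$ gives an \emph{affine} map $A_x$. The sum of the $k$ largest eigenvalues of $A_x(t)$ is convex in $t$, by Ky Fan's maximum principle. Therefore
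\begin{equation}\label{eq:second}
\si_k(x+r)+\si_k(x-r)-2\si_k(x)\ge-C\,\omega(x)^{1/d}\,r^2,\qquad x,r\in\R.
\end{equation}

(1) After splitting, $\si_k$ is locally a sum of functions of the same kind for the factors. So we may assume $p=d$. By cutting off, we may also assume that $a\in C^{2d-1,1}(\R^m)$ has compact support and $|a|\le1$. Then \eqref{eq:second} holds on every line, with $\omega$ bounded independently of the line. So $\si_k$ is semiconvex. The ordered roots $\si_k-\si_{k-1}$, and hence all continuous roots, are locally DC.

(2) and (3). Return to the situation of \eqref{eq:second}, and let $d\ge2$, $\operatorname{supp}a\subseteq I_1$ and $\|a^{(2d)}\|_{L^1}\le1$. The weak type $(1,1)$ inequality gives $\int_{I_1}\omega^{1/d}\le C(d,I_1)$. Dividing \eqref{eq:second} by $r^2$ and letting $r\to0$ yields $\si_k''\ge-C\omega^{1/d}$ in the sense of distributions. So $\si_k''$ is a measure. It has compact support in $I_1$ and integral zero, whence
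\begin{equation}\label{eq:mass}
|\si_k''|(\R)\le C(d,I_1).
\end{equation}
For $d=1$ this is trivial. By splitting and cutting off, it follows that in (2) the ordered roots $\nu_i$ are locally DC.

It suffices to check \eqref{eq:match} at $t=0$, for a factor $P_b$ of degree $q\le p$ with $P_{b(0)}=Z^q$. The roots are Lipschitz, so $b_j(t)=O(|t|^j)$. Since $b_j\in C^{2p-1}\subseteq C^j$, the limit $\beta_j:=\lim_{t\to0}t^{-j}b_j(t)$ exists. Both the left and the right derivatives at $0$ of the roots of $P_b$ are then the roots of $P_\beta$. Now (2) follows from Lemma \ref{lem:DC}.

For (3), let $\Lambda$ be the maximum on the right-hand side. Take $0\le\chi\in C_c^\infty(I_1)$ with $\chi=1$ on $I_0$, and cut off with $\chi/(C\Lambda)$, where $C=C(d,I_0,I_1)$ is large. Then apply \eqref{eq:mass} and Lemma \ref{lem:DC}(1).
\end{proof}

In the conclusion, $W^{2,1}$ cannot be replaced by $W^{2,q}$ with $q>1$, because of the example of \cite{BBCP} quoted in the introduction. The hypothesis is sharp as well.

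\begin{example}\label{ex}
Fix a monic polynomial $W$ of degree $p$ such that $W+u$ has simple real roots $\mu_j(u)$ for $|u|\le1$. Note that $\mu_j'\ne0$. Let $I_n:=(\frac1{n+1},\frac1n)$. Choose $0\le\chi_n\in C_c^\infty(I_n)$ with $\chi_n=1$ on the middle third of $I_n$ and $|\chi_n^{(k)}|\le C_kn^{2k}$. Let $P_{a(t)}$ have the roots
\[
n^3\,2^{-sn}\chi_n(t)\,\mu_j(\sin2^nt),\qquad t\in I_n,
\]
and let $a=0$ elsewhere. Only $a_p$ contains the oscillating factor, so $|a^{(k)}|\le Cn^C2^{(k-sp)n}+Cn^C2^{-sn}$ on $I_n$ for $k\le sp$. Hence $a\in C^{sp-1,\al}(\R)$ for all $\al<1$.

Let $s=2$. On the middle third of $I_n$, a continuous root is one of the displayed functions, and its derivative has variation at least $cn$ for large $n$. So no root is DC, or of class $W^{2,1}$, near $0$. Multiplying by constant linear factors gives examples of any degree $d\ge p$ near $0$.
\end{example}

\section{Roots of G\r{a}rding hyperbolic polynomials}

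A real form $f$ of degree $d$ on $\R^n$ is \emph{G\r{a}rding hyperbolic} with respect to $v\in\R^n$ if $f(v)\ne0$ and $T\mapsto f(x-Tv)$ has only real roots for each $x\in\R^n$.

\begin{theorem}\label{thm:Garding}
For $y$ in an open set $U\subseteq\R^m$, let $f(y)$ be G\r{a}rding hyperbolic of degree $d$ with respect to $v(y)$, where $f$ and $v$ are of class $C^{2d-1,1}$. Consider the roots of $T\mapsto f(y)(x-Tv(y))$.
\begin{enumerate}
\item The sums $\si_k$ are locally semiconvex in $(y,x)\in U\times\R^n$.
\item Along any $W^{2,1}_{\loc}$-curve $\ga$ in $U\times\R^n$ there is a differentiable system $\la$ of the roots, and every such system is of class $C^1\cap W^{2,1}_{\loc}$.
\item If $I$ is a bounded open interval and $\ga\in W^{2,1}(I)$ takes values in a compact set $K\subseteq U\times\R^n$, then
\[
\|\la'\|_{L^\infty(I)}+\|\la''\|_{L^1(I)}\le C(f,v,K)\big(\|\ga'\|_{L^\infty(I)}+\|\ga''\|_{L^1(I)}\big).
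\]
If $f$ and $v$ are constant, the constant is independent of $K$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is Theorem \ref{thm:roots}(1), after division by the leading coefficient. For the rest, constants may depend on $f,v,K$. After cutting off outside a neighborhood of $K$, the function $\si_k$ is Lipschitz and semiconvex on all of $\R^{m+n}$. Applying the chain rule to its mollifications, we obtain
\[
|(\si_k\circ\ga)'|\le C|\ga'|,\qquad(\si_k\circ\ga)''\ge-C(|\ga'|^2+|\ga''|).
\]
Integration by parts gives $\int_I|\ga'|^2\le C(\|\ga'\|_{L^\infty}+\|\ga''\|_{L^1})$. Hence $(\si_k\circ\ga)''$ is a measure whose total variation on $I$ obeys the same bound.

Since the ordered roots are locally Lipschitz, their one-sided derivatives along $\ga$ agree with those along the tangent line of $\ga$. On lines, \eqref{eq:match} was verified in the proof of Theorem \ref{thm:roots}. So (2) and (3) follow from Lemma \ref{lem:DC}. The last assertion follows by homogeneity in $x$.
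\end{proof}

\begin{remark}
For constant $f$ and $v$ this contains \cite[Theorem 4.6]{Ra}; the uniformity statement there follows by integrating (3) over the additional parameters. The class $C^{2d-1,1}$ is sharp, as one sees by homogenizing Example \ref{ex}. The theorem also applies to families of real stable polynomials of degree $d$, because their homogenizations are G\r{a}rding hyperbolic with respect to each $v\in\R^n_{>0}\times\{0\}$ \cite[Proposition 1.1]{BB}.
\end{remark}

\section{Approximation at finitely many points}\label{sec:finite}

We now work towards exact representations by symmetric matrices.

\begin{definition}
A map $\la:\R\to\R^d$ with $\la_1\ge\dots\ge\la_d$ is \emph{admissible} if for each $x\in\R$ there is a Hermitian $d\times d$ matrix polynomial $A_x$ of degree $<s$ such that
\begin{equation}\label{eq:adm}
|\ld(A_x(t))-\la(t)|\le|t-x|^s,\qquad t\in\R.
\end{equation}
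\end{definition}

No relation between the different $A_x$ is assumed. Admissible maps are continuous, and they remain admissible under the \emph{rescaling} $\la\mapsto r^{-s}\la(x\pm r\,\cdot)$. In this section we merge finitely many of the $A_x$ by gluing their spectral curves.

By a \emph{real cover} we mean a branched covering $\pi:X\to\mathbb P^1$ of degree $d$ with an antiholomorphic involution $\iota$ of $X$ such that $\pi\circ\iota=\bar\pi$ and the fixed set of $\iota$ is $\pi^{-1}(\R\cup\{\infty\})$. The compact Riemann surface $X$ may be disconnected. Since the fixed set is a smooth curve, $\pi$ is unramified over $\R\cup\{\infty\}$.

\begin{lemma}\label{lem:Pi}
On a real cover there is a meromorphic $d\times d$ matrix function $\Pi$ such that:
\begin{enumerate}
\item $\Pi\,d\pi$ is holomorphic over $\C$, and $\Pi$ is holomorphic over $\infty$.
\item For $t\in\R$, the matrices $\Pi(\xi)$, $\xi\in\pi^{-1}(t)$, are the orthogonal projections onto $d$ mutually orthogonal lines in $\R^d$.
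\end{enumerate}
\end{lemma}

\begin{proof}
Each component contains fixed points and so is $\iota$-invariant. Taking direct sums, we may assume that $X$ is connected. The meromorphic functions $h$ with $h\circ\iota=\bar h$ form a field of degree $d$ over $\R(\pi)$. Those without poles over $\C$ form the integral closure $\mathcal O$ of $\R[\pi]$. The minimal polynomial of a primitive element $z\in\mathcal O$ is real-rooted. Let $\Phi$ be the homomorphism on $\mathcal O$ given by Theorem \ref{thm:Hanselka}. As the trace form is nondegenerate,
\[
\Phi(h)(\tau)=\sum_{\pi(\xi)=\tau}h(\xi)\Pi(\xi),\qquad h\in\mathcal O,
\]
for a matrix $\Pi$ with entries in the codifferent of $\mathcal O$ over $\R[\pi]$. Thus at a point over $\C$ of ramification index $e$, the pole of $\Pi$ has order at most $e-1$, and $\Pi\,d\pi$ is holomorphic. If $t$ is real and $z$ is injective on $\pi^{-1}(t)$, the choice $h=z^k$, $k\ge0$, shows that the $\Pi(\xi)$ are the spectral projections of $\Phi(z)(t)$. This gives (2), by continuity. In particular $\Pi$ is bounded over $\R$, so it has no pole over $\infty$.
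\end{proof}

Call a holomorphic function \emph{$n$-valent} if it is constant or takes no value more than $n$ times.

\begin{lemma}\label{lem:valent}
Let $\Omega\subseteq\C$ be a domain, $K\subseteq\Omega$ compact, and $J\subseteq\Omega$ a nondegenerate closed segment. Then $\max_K|w|\le C(n,\Omega,K,J)\max_J|w|$ for all $n$-valent $w$ on $\Omega$.
\end{lemma}

\begin{proof}
By Cartwright's theorem \cite{Ca}, an $n$-valent function $\sum w_k\tau^k$ on the unit disc has modulus at most $C_n(1-|\tau|)^{-2n}\max_{k\le n}|w_k|$. By Cauchy's estimates along chains of discs, a family of $n$-valent functions that is bounded on one disc is locally bounded on $\Omega$. We may assume that $K$ contains a disc. Then the functions with $\max_K|w|=1$ form a normal family, and none of its limit functions vanishes identically on $J$.
\end{proof}

For $S\subseteq\R$ put $\de_S:=\dist(\cdot,S)$.

\begin{proposition}\label{prop:finite}
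Let $\la$ be admissible and let $S\subseteq\R$ have $n\ge1$ elements. There is a smooth curve $A_S:\R\to\Sym(d)$ such that
\[
\|A_S^{(s)}\|\le C\quad\text{and}\quad|\ld(A_S)-\la|\le C\de_S^s\quad\text{on }\R,\qquad C=C(d,s,n).
\]
\end{proposition}

\begin{proof}
In this proof all bounds may depend on $n$. Let $S=\{x_1,\dots,x_n\}$. Let $X_k$ be the disjoint union of the compact Riemann surfaces of the irreducible factors of $\det(Z\I-A_{x_k}(\tau))$, repeated according to multiplicity. The factors are real-rooted for real $\tau$, so $\tau$ makes $X_k$ a real cover. The coordinate $Z$ defines a function $Z_k$ on $X_k$ which is holomorphic over $\C$ and $O(|\tau|^{s-1})$ at infinity. The set $\Sigma$ consisting of $S$ and all branch points of these covers has bounded cardinality.

\emph{An open cover of $\mathbb P^1$.} For $k\ge2$ let $r_k:=\min_{j<k}|x_k-x_j|$. By the pigeonhole principle there is $\rho_k\in[cr_k,r_k/10]$ such that $\{\rho_k/8\le|\tau-x_k|\le8\rho_k\}$ misses $\Sigma$. Put
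\[
D_k:=\{|\tau-x_k|<4\rho_k\},\qquad V_k:=\{\rho_k/4<|\tau-x_k|<4\rho_k\}.
\]
For $2\le j<k$ we have $|x_k-x_j|\notin[\rho_j/8,8\rho_j]$ and $4\rho_k<|x_k-x_j|/2$. Hence $\overline D_k\cap\overline V_j=\emptyset$.

Start with $\Omega_1=\mathbb P^1$. At step $k$, the disc $\overline D_k$ lies in one of the sets $\Omega_1,\dots,\Omega_{k-1}$, say $\Omega_{k'}$, and misses the others. Remove $D_k\setminus V_k$ from $\Omega_{k'}$ and put $\Omega_k:=D_k$. In the end the $\Omega_j$ cover $\mathbb P^1$, the only overlaps are $\Omega_k\cap\Omega_{k'}=V_k$, and
\begin{equation}\label{eq:near}
|\tau-x_j|\le C\dist(\tau,S),\qquad\tau\in\Omega_j\cap\C.
\end{equation}
Indeed, \eqref{eq:near} holds after each step for the points used so far: on $D_k$ the nearest of them is $x_k$, and off $D_k\setminus V_k$ we have $\min_{j<k}|\tau-x_j|\le|\tau-x_k|+r_k\le C|\tau-x_k|$.

\emph{Gluing.} Over $V_k$ the covers $X_k$ and $X_{k'}$ are trivial, and the involutions act on each sheet by conjugation. To see this, note that a section over $V_k\cap\{\operatorname{Im}\tau\ge0\}$ takes $\iota$-fixed values on both real segments, and so extends by reflection. Let $z_1,\dots,z_d$ and $\tilde z_1,\dots,\tilde z_d$ be the branches of $Z_k$ and $Z_{k'}$ on these sheets. The difference of any two of these $2d$ functions is algebraic of bounded degree, hence of bounded valence. So if we cut $[x_k+\rho_k,x_k+2\rho_k]$ into a large bounded number of equal parts, then on one part $J$ both families are decreasingly ordered, after renumbering the sheets. By \eqref{eq:adm} and \eqref{eq:near}, $|z_i-\tilde z_i|\le C\rho_k^s$ on $J$. By Lemma \ref{lem:valent}, such a bound holds on
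\[
V_k':=\{\rho_k/2\le|\tau-x_k|\le3\rho_k\}.
\]

Glue the pieces $X_j|_{\Omega_j}$ by identifying equally numbered sheets over each $V_k$. The result is a real cover $\pi:X\to\mathbb P^1$ with boundedly many branch points. Let $\Pi$ be as in Lemma \ref{lem:Pi}. Its entries have boundedly many poles, counted with multiplicity, so they have bounded valence on each sheet over $V_k$. They are bounded by $1$ over $J$. By Lemma \ref{lem:valent}, $\|\Pi\|\le C$ over $V_k'$. Put
\[
B_j(\tau):=\sum_{\pi(\xi)=\tau}Z_j(\xi)\Pi(\xi),\qquad\tau\in\Omega_j\cap\C.
\]
This function is holomorphic, since $B_j\,d\tau$ is the trace of a holomorphic form. For real $\tau$ it is real symmetric and has the eigenvalues of $A_{x_j}(\tau)$. Moreover $\|B_k-B_{k'}\|\le C\rho_k^s$ on $V_k'$.

\emph{Conclusion.} Fix a smooth $\chi:\C\to[0,1]$ with $\chi=1$ for $|\tau|\le1$ and $\chi=0$ for $|\tau|\ge2$, and let $\chi_k(\tau):=\chi((\tau-x_k)/\rho_k)$. Define $B:=\chi_kB_k+(1-\chi_k)B_{k'}$ on each $V_k$, and $B:=B_j$ on the rest of $\Omega_j\cap\C$. Then $A_S:=B|_\R$ satisfies the estimate for the eigenvalues, by \eqref{eq:adm}, \eqref{eq:near} and Weyl's inequality.

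We have $\bar\p B=\sum_k\beta_k$, where $\beta_k:=(B_k-B_{k'})\bar\p\chi_k$. By Cauchy's estimates, the derivatives of $\beta_k$ of order $s$ are bounded by $C/\rho_k$. As $\beta_k$ is supported in $D_k$, the derivatives of order $s$ of its Cauchy transform $u_k$ are bounded by $C$. The function $B-\sum_ku_k$ is entire and $O(|\tau|^{s-1})$ at infinity, so it is a polynomial of degree $<s$. Hence $\|A_S^{(s)}\|\le C$.
\end{proof}

\section{Regular intervals}

The constant in Proposition \ref{prop:finite} depends on $n$, so we cannot let $S$ become dense. Instead we choose a set $S$ of bounded cardinality away from which the gaps between the $\la_i$ vary slowly. There we will be able to correct $A_S$.

\begin{definition}
A compact interval $J$ is \emph{$K$-regular} for $\la$ if each of the functions $|\la_i-\la_j|+|J|^s$ varies on $J$ by a factor of at most $K$.
\end{definition}

\begin{proposition}\label{prop:regular}
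Let $d\ge2$ and let $\la$ be admissible. There is a set $S\subseteq\R$ with at most $C$ elements such that $\de_S\le2$ on $[-1,1]$ and $I(t,c\,\de_S(t))$ is $C$-regular for all $t\in[-1,1]\setminus S$.
\end{proposition}

\begin{proof}
Let $e_k(t,u)$, $1\le k\le\binom d2$, be the elementary symmetric functions of the numbers
\begin{equation}\label{eq:gaps}
(\la_i(t)-\la_j(t))^2+u^{2s},\qquad i<j,
\end{equation}
and let $G:=\prod_ke_k$. Define $e_{k,x}$ and $G_x$ in the same way from the eigenvalues of $A_x(t)$. All these functions are even polynomials in $u$ with nonnegative coefficients. The functions $e_{k,x}$ and $G_x$ are polynomials in $(t,u)$ of degree at most $N_0=N_0(d,s)$. By \eqref{eq:adm},
\begin{equation}\label{eq:compare}
e_k(t,u)\asymp e_{k,x}(t,u)\quad\text{and}\quad G(t,u)\asymp G_x(t,u)\qquad\text{for }u\ge|t-x|.
\end{equation}
For $r>0$ put
\[
\phi(x,r):=\max_{t\in I(x,r)}G(t,r),\qquad\ka(x,r):=\phi(x,r)/G(x,r).
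\]
Let $b_j(x)$ be the norm of the homogeneous part of degree $j$ in the expansion of $G_x$ at $(x,0)$. Then
\begin{equation}\label{eq:phi}
\phi(x,r)\asymp\max_{|t-x|,|u|\le r}|G_x(t,u)|\asymp\sum_{j=0}^{N_0}b_j(x)r^j.
\end{equation}
Hence $\phi$ and $\ka$ change by bounded factors when $r$ does, and $\phi(t,r)\asymp\phi(x,r)$ for $t\in I(x,r)$.

\smallskip
\emph{Step 1. If $\ka(x,r)\le K$, then $\ka(\cdot,r)\le C$ on $I(x,cr)$, and this interval is $C$-regular. Here $c$ and $C$ also depend on $K$.}

For polynomials of bounded degree, the product of the maxima on an interval is comparable to the maximum of the product. So $\max_{I(x,r)}e_{k,x}(\cdot,r)\le Ce_{k,x}(x,r)$ for each $k$. By Markov's inequality and \eqref{eq:compare}, each $e_k(\cdot,r)$ varies by a bounded factor on some $I(x,cr)$. This bounds $\ka$. The $k$-th largest of the numbers \eqref{eq:gaps} is comparable to $e_k/e_{k-1}$. So for $u=r$ and $t\in I(x,cr)$ their logarithms stay in a union of $\binom d2$ intervals of bounded length. By continuity, each of the logarithms has bounded oscillation.

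\smallskip
\emph{Step 2. The induction.} Let $c_1=c_1(d,s)>0$ be small. We say that $(x,R)$ has \emph{order $\le N$} if
\[
\phi(t,r)\ge c_1(r/R)^N\phi(t,R)\qquad\text{for }t\in I(x,R),\ 0<r\le R.
\]
By \eqref{eq:phi}, every pair has order $\le N_0$, and no pair has order $\le-1$. We prove the following by induction on $N\le N_0$.

\smallskip
$(*_N)$ \emph{There are $\eta_N,C_N>0$, depending only on $d,s,N$, such that for each $(x,R)$ of order $\le N$ there is a nonempty set $S\subseteq I(x,R)$ with at most $C_N$ elements and}
\[
\ka(t,\de_S(t))\le C_N\qquad\text{whenever } t\notin S\text{ and }\dist(t,S\cup\{x\})\le\eta_NR.
\]

This implies the proposition. Indeed, take an $\eta_{N_0}$-net $\{x_i\}$ of $[-1,1]$ of bounded cardinality, let $S_i$ be the set for $(x_i,1)$, and put $S:=\bigcup S_i$. Let $t\in[-1,1]\setminus S$. If $\de_S(t)\le\eta_{N_0}$, use a set $S_i$ with $\de_{S_i}(t)=\de_S(t)$. Otherwise use a set $S_i$ with $|t-x_i|\le\eta_{N_0}$, for which $\de_{S_i}(t)\asymp\de_S(t)\asymp1$. In both cases $\ka(t,\de_S(t))\le C$, and Step 1 applies.

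The statement $(*_{-1})$ is empty. Assume $(*_{N-1})$, and let $(x,R)$ have order $\le N$. After rescaling, $(x,R)=(0,1)$. With a large constant $K_1=K_1(d,s)$ and $\sup\emptyset:=0$, put
\[
\psi(t,r):=\frac{\phi(t,r)}{r^N\phi(t,1)},\qquad\varrho(t):=\sup\{r\in(0,1]:\psi(t,r)>K_1\}.
\]
The function $\varrho$ is lower semicontinuous. We claim:
\begin{equation}\label{eq:drop}
\text{if }0<r<\varrho(z),\text{ then $(z,r)$ has order }\le N-1.
\end{equation}
By \eqref{eq:phi}, $\psi\asymp\psi_-+\psi_+$, where $\psi_-$ and $\psi_+$ are the sums of $r^{j-N}b_j(t)/\sum_ib_i(t)$ over $j<N$ and over $j\ge N$. For $r\le1$ we have $\psi_+\le1$, and $r\psi_-$ is nonincreasing in $r$. So $r<\varrho(z)$ gives $\psi(z,r)\ge cK_1$, and then $\psi(t,r)\ge c'K_1$ for $t\in I(z,r)$. For large $K_1$ it follows that $\psi(t,r)\asymp\psi_-(t,r)$. Thus $\psi(t,r')\ge c''(r/r')\psi(t,r)$ for $r'\le r$. Since $c''$ does not depend on $c_1$, we may assume $c_1\le c''$, which proves \eqref{eq:drop}.

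\smallskip
\emph{Step 3. There is $\ep=\ep(d,s)\in(0,\frac1{10}]$ such that $\ka(z,h)\le1/\ep$ whenever $y,z\in[-1,1]$, $0<h=|y-z|\le3\ep$, and $\varrho(y),\varrho(z)\le2\ep h$.}

This is a cone splitting argument, as used for instance in \cite{CN}. Under these assumptions,
\[
\phi(w,r)\le K_1r^N\phi(w,1)\le C(r/h)^N\phi(z,h)\qquad\text{for }w\in\{y,z\},\ 2\ep h<r\le1.
\]
Suppose that the assertion fails for $\ep=1/\ell$, for all $\ell\ge10$, and rescale so that $z=0$ and $y=1$. We obtain admissible maps $\la^\ell$ such that, with $M_\ell:=\phi^\ell(0,1)$,
\[
G^\ell(0,1)/M_\ell\to0,\qquad\limsup_\ell\phi^\ell(w,r)/M_\ell\le Cr^N\quad(w=0,1,\ r>0).
\]
By \eqref{eq:phi} we may assume that $G_0^\ell/M_\ell$ converges to a nonzero polynomial $q(t,u)$. Let $g(t)u^k$ be its leading term in $u$; then $g\ge0$.

Fix $t$. By \eqref{eq:compare}, the polynomials $G^\ell(t,\cdot)/M_\ell$ form a bounded sequence, and each limit point is comparable to $q(t,\cdot)$ for large $u$. So each limit point has degree at most $k$, and its coefficient of $u^k$ is at least $cg(t)$. Its other coefficients are nonnegative. Hence
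\[
\liminf_\ell G^\ell(t,u)/M_\ell\ge cg(t)u^k\qquad\text{for \emph{all} }u>0.
\]
It follows that $g(0)=0$ and that $\max_{I(w,r)}g\le Cr^{N-k}$ for $w=0,1$ and all $r>0$. So $g$ is a constant multiple both of $t^{N-k}$ and of $(t-1)^{N-k}$. Then $g$ is constant, hence zero, a contradiction.

\smallskip
\emph{Step 4. Proof of $(*_N)$.} If $\varrho(0)>\ep^2$, apply $(*_{N-1})$ to $(0,\ep^2)$. Otherwise let $y$ minimize $\varrho(t)+\ep|t|$ on $\R$. Then $|y|\le\ep$, and $\varrho(y)\le\varrho(z)+\ep h_z$ for all $z$, where $h_z:=|z-y|$.

For $0<h_z\le3\ep$ we define a set $S_z$. If $\varrho(z)>\ep h_z$, let $S_z\subseteq I(z,\ep h_z)$ be given by \eqref{eq:drop} and $(*_{N-1})$. Otherwise let $S_z:=\emptyset$; in this case $\ka(z,h_z)\le1/\ep$ by Step 3.

The polynomial $H(t):=G_y(t,t-y)$ satisfies $H(t)\asymp G(t,h_t)$. Also
\[
\phi(t,h_t)\le C\max_{I(y,h_t)}G_y(\cdot,h_t)\le C\max_{[y+h_t/2,\,y+h_t]}G_y(\cdot,h_t)\le C\max_{I(y,h_t)}H.
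\]
Therefore, with $\zeta$ running through the complex zeros of $H$,
\begin{equation}\label{eq:zeros}
\ka(t,h_t)\le C\prod_\zeta\big(1+2h_t/|t-\zeta|\big),\qquad t\ne y.
\end{equation}
Let $\mathcal Z$ be the set of those $z=\operatorname{Re}\zeta$ with $0<h_z\le3\ep$, and put $S:=\{y\}\cup\bigcup_{z\in\mathcal Z}S_z$. Let $\theta>0$ be small in terms of $\ep$ and $\eta_{N-1}$. We bound $\ka(t,\de_S(t))$, for $t\notin S$, in two cases.

Suppose that $\de_S(t)\le\theta h_t$. A point of $S$ nearest to $t$ lies in some $S_z$, and $h_t\le\theta h_t+(1+\ep)h_z$. So $\de_S(t)=\de_{S_z}(t)\le2\theta h_z\le\eta_{N-1}\ep h_z$, and $(*_{N-1})$ gives the bound.

Suppose that $\de_S(t)>\theta h_t$ and $h_t\le2\ep$. Since $\de_S(t)\le h_t$, it suffices to bound $\ka(t,h_t)$. This is done by \eqref{eq:zeros} unless $|t-z|<\theta h_t$ for some $z=\operatorname{Re}\zeta$. Then $z\in\mathcal Z$ and $h_z\asymp h_t$. If $S_z=\emptyset$, Step 1 at $(z,h_z)$ gives the bound. If $S_z\ne\emptyset$, then $|t-z|\le\eta_{N-1}\ep h_z$, so that $\ka(t,\de_{S_z}(t))\le C_{N-1}$. This suffices, because $\theta h_t<\de_{S_z}(t)\le h_t$.

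The two cases cover all $t\notin S$ with $\dist(t,S\cup\{0\})\le\ep\theta$. This proves $(*_N)$.
\end{proof}

\section{Eigenvalues of symmetric matrices}

For a compact interval $J$ and a matrix function $B\in C^{s-1,1}(J)$ put
\[
\|B\|_J:=\max_{0\le j\le s}|J|^j\|B^{(j)}\|_{L^\infty(J)}.
\]
By interpolation, this norm is controlled by its terms with $j=0$ and $j=s$. Let $\la$ be admissible. An \emph{$L$-approximation on $J$} is a curve $A\in C^{s-1,1}(J,\Sym(d))$ with $\|A^{(s)}\|\le L$ and $|\ld(A)-\la|\le L|J|^s$. It is \emph{exact} if $\ld(A)=\la$.

We shall use Kato's construction \cite[II.4.2]{Ka}. If $E_\al(t)$ are complementary orthogonal projections, a solution of $Q'=(\sum_\al E_\al'E_\al)Q$ with orthogonal initial value is orthogonal, and each $Q^TE_\al Q$ is constant. Bounds for the $\|E_\al\|_J$ give a bound for $\|Q\|_J$.

\begin{lemma}\label{lem:blocks}
Let $J$ be $K$-regular and $L\ge1$. There are a partition of $\{1,\dots,d\}$ into \emph{clusters} $\al$, a matrix function $M=\bigoplus_\al m_\al\I_\al$ on $J$ with scalar $m_\al$, and $C=C(d,s,K,L)$ such that:
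\begin{enumerate}
\item $|\la_i-\la_j|\le C|J|^s$ on $J$ if $i$ and $j$ lie in the same cluster.
\item Every $L$-approximation on $J$ has the form $A=Q(M+B)Q^T$, where $Q$ is orthogonal, $B=\bigoplus_\al B_\al$, $\|Q\|_J\le C$ and $\|B\|_J\le C|J|^s$. The eigenvalues of $m_\al\I_\al+B_\al$ are $\ld_i(A)$, $i\in\al$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $|J|=1$; bounds may depend on $K$ and $L$. By regularity, the range of each $|\la_i-\la_j|$ meets only boundedly many of the intervals $10L\cdot[5^k,5^{k+1}]$, $k\ge0$. So there is $\Theta\in[10L,C]$ such that each $|\la_i-\la_j|$ is either $\le\Theta$ on all of $J$ or $\ge5\Theta$ on all of $J$. The first alternative is an equivalence relation, and its classes are the clusters.

Write $A=A^0+A^1$, where $A^0$ is a Taylor polynomial of degree $<s$ and $\|A^1\|_J\le L$. The operator $\ad A^0=[A^0,\cdot]$ is self-adjoint for the Hilbert--Schmidt product, and its eigenvalues are within $4L$ of the numbers $\la_i-\la_j$. Let $w\in\C$, $|w|=3\Theta$. Then $\mathcal R:=(w-\ad A^0)^{-1}$ has norm at most $1/\Theta$, and $|\det(w-\ad A^0)|$ varies on $J$ by a bounded factor. By Cramer's rule, the entries of $\mathcal R$ are polynomials of bounded degree divided by this determinant. So Markov's inequality gives $\|\mathcal R\|_J\le C$. Since $\|\mathcal R\ad A^1\|\le1/5$ pointwise, also $(w-\ad A)^{-1}=(1-\mathcal R\ad A^1)^{-1}\mathcal R$ is bounded in $\|\cdot\|_J$.

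Let $E_\al\in C^{s-1,1}(J)$ be the spectral projections of $A$ for the clusters. Integration over $|w|=3\Theta$ shows that the operators
\[
\mathcal E:Y\mapsto\sum_\al E_\al YE_\al\qquad\text{and}\qquad(\ad A)\circ\mathcal E
\]
are bounded in $\|\cdot\|_J$. We have $\mathcal E(E_\al)=E_\al$, and $E_\al^2=E_\al$ implies $\mathcal E(E_\al')=0$. Hence $E_\al'=\mathcal E'(E_\al)$, and so $\|E_\al\|_J\le C$. Kato's construction gives $Q$ with $\|Q\|_J\le C$ and $Q^TAQ=\bigoplus_\al(m_\al^A\I_\al+B_\al^A)$, where the $B_\al^A$ are traceless. In this frame $(\ad A)\circ\mathcal E$ acts on the block $\al$ as $\ad B_\al^A$. Since $\ad$ is injective on traceless matrices, $\|B_\al^A\|_J\le C$. Thus $\|(A-m_\al^A)E_\al\|_J\le C$.

It remains to make $M$ independent of $A$. Fix one $L$-approximation $\tilde A$ and put $m_\al:=m_\al^{\tilde A}$. The argument above applies to $A\oplus\tilde A$, with each $\la_i$ doubled and the same $\Theta$. It bounds $\|(A-\frac12(m_\al^A+m_\al))E_\al\|_J$. Taking the trace gives $\|m_\al^A-m_\al\|_J\le C$, and this difference can be absorbed into $B_\al$.
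\end{proof}

\begin{lemma}\label{lem:join}
Let $A_0,A_1\in C^{s-1,1}(J,\Sym(d))$ satisfy $\ld(A_0)=\ld(A_1)$ and $\|A_i\|_J\le L$. There is $A\in C^{s-1,1}(J,\Sym(d))$ with the same eigenvalues and $\|A\|_J\le CL$ which equals $A_0$ near the left end of $J$ and $A_1$ near the right end.
\end{lemma}

\begin{proof}
We use induction on $d$. We may assume that $|J|=L=1$ and that the $A_i$ are traceless. If $\mu:=\max_J\|A_0\|$ vanishes, as it does for $d=1$, there is nothing to prove. Otherwise take $J'\subseteq J$ of length $\mu^{1/s}$ containing a maximum point. By interpolation, $\|A_i\|_{J'}\le C\mu$. At the maximum point two consecutive eigenvalues differ by at least $\mu/d$. So they differ by at least $\mu/2d$ on an interval $J''\subseteq J'$ of length $c|J'|$.

The Riesz formula for the two corresponding spectral projections and Kato's construction give $A_i=Q_i(B_i\oplus\tilde B_i)Q_i^T$ on $J''$, with $Q_i$ in $SO(d)$ and $\|Q_i\|_{J''}\le C$. Join $B_0$ to $B_1$ by $B$, and $\tilde B_0$ to $\tilde B_1$ by $\tilde B$, using the induction hypothesis. Join $Q_0$ to $Q_1$ by a curve $Q$ in $SO(d)$ with $\|Q\|_{J''}\le C$: reparameterize both to be constant on the middle third of $J''$, and insert a reparameterized geodesic there. Put $A:=Q(B\oplus\tilde B)Q^T$ on $J''$, $A:=A_0$ to the left of $J''$, and $A:=A_1$ to the right. On $J''$ we have $\|A^{(j)}\|\le C\mu^{1-j/s}\le C$ for $j\le s$.
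\end{proof}

\begin{lemma}\label{lem:patch}
Let $I\subseteq\R$ be a closed interval and let $\de:\R\to[0,\infty)$ be $1$-Lipschitz. Let $\hat A\in C^{s-1,1}(\R,\Sym(d))$ satisfy $\|\hat A^{(s)}\|\le L$ and $|\ld(\hat A)-\la|\le L\de^s$. Suppose that, for each $t\in I$ with $\de(t)>0$, the interval $I(t,\de(t)/2)$ is $K$-regular and carries an exact $L$-approximation. Then there is $A\in C^{s-1,1}(I,\Sym(d))$ with $\ld(A)=\la$ and $\|A^{(s)}\|\le C(d,s,K,L)$.
\end{lemma}

\begin{proof}
Bounds may depend on $K$ and $L$. Subdivide each component of $\{\de>0\}$ by points $t_n$, $n\in\mathbb Z$, with $t_{n+1}=t_n+\de(t_n)/10$. We only consider the intervals $[t_n,t_{n+1}]$ that contain a point $t\in I$, and their endpoints. For these, $[t_{n-1},t_{n+2}]\subseteq I(t,\de(t)/2)$, and its three pieces have length comparable to $\de(t)$. So all intervals used below are $C$-regular.

On $J_n:=[t_{n-1},t_{n+1}]$, Lemma \ref{lem:blocks} writes $\hat A$ as $\hat Q(M+\hat B)\hat Q^T$, and an exact approximation as $Q(M+B)Q^T$. Then $A_n:=\hat Q(M+B)\hat Q^T$ is exact and $\|A_n-\hat A\|_{J_n}\le C|J_n|^s$.

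On $J:=[t_n,t_{n+1}]$ let $\tilde A:=(1-\chi)A_n+\chi A_{n+1}$, where $\chi=0$ on the first third, $\chi=1$ on the last third, and $\|\chi\|_J\le C$. Then $\|\tilde A-\hat A\|_J\le C|J|^s$, so $\tilde A$ is a $C$-approximation. A new application of Lemma \ref{lem:blocks}, now on $J$, gives $\tilde A=\tilde Q(M+\tilde B)\tilde Q^T$ and $A_n=Q(M+B)Q^T$. On the two outer thirds, $\tilde B_\al$ and $B_\al$ have the same eigenvalues. By Lemma \ref{lem:join} we can pass from $\tilde B_\al$ to $B_\al$ on the first third and back on the last third. Call the resulting block matrix $B^\sharp$, and put $A:=\tilde Q(M+B^\sharp)\tilde Q^T$ on $J$. This curve is exact, equals $A_n$ near $t_n$ and $A_{n+1}$ near $t_{n+1}$, and satisfies $\|A-\hat A\|_J\le C|J|^s$.

We have defined $A$ on $I\cap\{\de>0\}$, with $\|(A-\hat A)^{(j)}\|\le C\de^{s-j}$ for $j\le s$. On $\{\de=0\}$ the curve $\hat A$ has the eigenvalues $\la$, and we put $A:=\hat A$. Since $\de\le\dist(\cdot,\{\de=0\})$, the function $A-\hat A$ is of class $C^{s-1,1}$ on $I$, with bounded $s$-th derivative.
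\end{proof}

The eigenvalues of a Hermitian curve with $\|A^{(s)}\|\le1$ are admissible, by Taylor's formula. We can now prove the converse. The last step of the proof is a decomposition according to size, like those in \cite{FP,Bo}.

\begin{theorem}\label{thm:Taylor}
If $\la:\R\to\R^d$ is admissible, then $\la=\ld(A)$ for a curve $A\in C^{s-1,1}(\R,\Sym(d))$ with $\|A^{(s)}\|_{L^\infty}\le C(d,s)$.
\end{theorem}

\begin{proof}
We use induction on $d$. For $d=1$, Proposition \ref{prop:finite} with $n=s+1$ bounds the divided differences of $\la$ of order $s$, which gives the assertion. Let $d\ge2$. The mean $\bar\la$ of the $\la_i$ is admissible, and so is $\frac12(\la_i-\bar\la)_i$. Hence we may assume that $\sum_i\la_i=0$.

\emph{We claim that there is $D=D(d,s)\ge2$ such that $I(x_0,R)$ carries an exact $C$-approximation whenever $|\la(x_0)|=DR^s>0$.}

Rescale so that $x_0=0$ and $R=1$. Take $S$ and $c\le1/2$ from Proposition \ref{prop:regular}, and put $\de:=c\,\de_S$. Fix $t\in[-1,1]\setminus S$ and let $J:=I(t,\de(t))$. By Proposition \ref{prop:finite}, the curves $A_{\{x\}}$, $x\in J$, are $C$-approximations on $J$. So Lemma \ref{lem:blocks} gives
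\[
A_{\{x\}}=Q_x(M+B_x)Q_x^T\quad\text{on }J,
\]
with constants independent of $D$.

The polynomial $A_t$ from \eqref{eq:adm} has degree $<s$ and $\|A_t(0)\|\ge D-1$. As $\de(t)\le1$, this implies $\max_J\|A_t\|\ge c'(D-1)\de(t)^{s-1}$. Therefore
\[
\max_J(\la_1-\la_d)\ge\max_J|\la|\ge(c'(D-1)-1)\,\de(t)^s.
\]
By Lemma \ref{lem:blocks}(1), there are at least two clusters if $D$ is large.

Let $\chi\ge0$ be smooth and supported in $J$, with $\chi=1$ on $I(t,\de(t)/2)$ and $\|\chi\|_J\le C$. For a cluster $\al$ put $\mu_\al:=\chi\cdot(\la_i-m_\al)_{i\in\al}$, extended by zero. For $x\in J$, the curve $\chi B_{x,\al}$ has bounded $s$-th derivative on $\R$, and its eigenvalues are within $C|\cdot-x|^s$ of $\mu_\al$. For $x\notin J$, the curve belonging to the nearest endpoint of $J$ has the same properties. Passing to Taylor polynomials at $x$, we see that $\mu_\al/C$ is admissible.

By induction, $\mu_\al=\ld(B_\al)$ with $\|B_\al^{(s)}\|\le C$. Since $|\mu_\al|\le C|J|^s$, we have $\|B_\al\|_J\le C|J|^s$. With $B:=\bigoplus_\al B_\al$, the curve
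\[
Q_t(M+B)Q_t^T=A_{\{t\}}+Q_t(B-B_t)Q_t^T
\]
is an exact $C$-approximation on $I(t,\de(t)/2)$. The claim now follows from Lemma \ref{lem:patch} with $I=[-1,1]$ and $\hat A=A_S$.

To finish the proof, put
\[
R(x):=(|\la(x)|/D)^{1/s},\qquad\de(t):=\sup_{x\in\R}\big(R(x)-|t-x|\big).
\]
The supremum is finite, because $|\la(x)|\le|x|^s+O(|x|^{s-1})$ at infinity and $D\ge2$. The function $\de$ is nonnegative and $1$-Lipschitz, and $|\la|\le D\de^s$. If $\de(t)>0$, the interval $I(t,\de(t)/2)$ is therefore $C$-regular. It lies in some $I(x,R(x))$, so by the claim it carries an exact $C$-approximation. Apply Lemma \ref{lem:patch} with $I=\R$ and $\hat A=0$.
\end{proof}

\begin{theorem}\label{thm:Lax}
Let $P_a$ be real-rooted of degree $d$ on an open interval $I$, with roots of multiplicity at most $p$. If $a\in C^{sp-1,1}(I)$, then there is $A\in C^{s-1,1}(I,\Sym(d))$ such that
\[
P_{a(t)}(Z)=\det(Z\I-A(t)),\qquad t\in I.
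\]
If $I_0\Subset I_1\Subset I$ are open intervals and $a\in C^{sd-1,1}(\overline I_1)$, then on $I_0$ there is such a representation with
\[
\|A\|_{C^{s-1,1}(\overline I_0)}\le C(d,s,I_0,I_1)\,\max_j\|a_j\|_{C^{sd-1,1}(\overline I_1)}^{1/j}.
\]
\end{theorem}

\begin{proof}
For the second assertion, cut off as in the proof of Theorem \ref{thm:roots}(3), so that $|a|\le1$ and $|a^{(sd)}|\le1$ on $\R$. By Taylor's formula and Proposition \ref{prop:one}, $\ld(P_a)/C$ is admissible. Apply Theorem \ref{thm:Taylor} and interpolate, using $\|A\|=|\ld(P_a)|\le2$.

For the first assertion, splitting and direct sums now give a representation near each point of $I$. Cover $I$ by a locally finite chain of such neighborhoods, and join consecutive representations on their overlaps by Lemma \ref{lem:join}.
\end{proof}

G\r{a}rding hyperbolic polynomials in four or more variables are in general not determinants of symmetric linear pencils \cite{LPR}. Along curves they are determinantal, with no loss of regularity.

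\begin{corollary}
Let $f$ be G\r{a}rding hyperbolic of degree $d$ with respect to $v\in\R^n$, and let $x\in C^{s-1,1}(I,\R^n)$. Then $f(x(t)+Tv)=f(v)\det(T\I+A(t))$ for some $A\in C^{s-1,1}(I,\Sym(d))$. In particular, every $C^{s-1,1}$-curve of Hermitian matrices has the same eigenvalues as a $C^{s-1,1}$-curve of real symmetric matrices.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:join} the assertion is local, so let $x$ have compact support in $\R$. The ordered roots of $T\mapsto f(\xi-Tv)$ are globally Lipschitz in $\xi$ \cite[Proposition 4.1]{Ra}. Along a Taylor polynomial of $x$ of degree $s-1$ they are the eigenvalues of a symmetric polynomial matrix, by Theorem \ref{thm:Hanselka}. This matrix is $O(|t|^{s-1})$, so it has degree $<s$. Thus a positive multiple of the ordered roots along $x$ is admissible, and Theorem \ref{thm:Taylor} applies. The last statement is the case $f=\det$, $v=\I$.
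\end{proof}

\begin{remark}
In Theorem \ref{thm:Lax} it is not enough that $a\in C^{sp-1,\al}$ for all $\al<1$. Suppose that $A\in C^{s-1,1}$ represents the polynomial of Example \ref{ex} near $0$. Let $t_n\in2^{1-n}\pi\mathbb Z$ be closest to the midpoint of $I_n$. The curves $\tau\mapsto n^{-3}2^{sn}A(t_n+2^{-n}\tau)$ are uniformly bounded on intervals that exhaust $\R$, and their $s$-th derivatives tend to zero. A subsequence converges to a bounded polynomial, that is, to a constant matrix. But the limit has the eigenvalues $\mu_j(\sin\tau)$.

The restriction to one parameter is also necessary. If $Z^2-(x_1^2+x_2^2+x_3^2)$ were the characteristic polynomial of a differentiable map $A:\R^3\to\Sym(2)$, then $dA(0)$ would embed $\R^3$ into the plane of traceless symmetric matrices. Theorem \ref{thm:roots}(1), in contrast, holds for any number of parameters.
\end{remark}

\end{document}
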